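\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[HSL surfaces without a Willmore bound]{Compactness of Hamiltonian Stationary Lagrangian Surfaces without a Willmore Energy Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

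\begin{abstract}
We show that closed Hamiltonian stationary Lagrangian surfaces in a compact region of a K\"ahler surface have a bubble tree limit as soon as their areas and genera are bounded. On each component of the limit they either converge smoothly away from finitely many points or collapse onto finitely many arcs of magnetic geodesics. No area is lost for spheres, or when the Willmore energy of a cylinder grows with its conformal length at a rate less than $\pi/2$. This constant is optimal.
\end{abstract}

\maketitle

\section{Introduction}

We study the limits of closed Hamiltonian stationary Lagrangian surfaces in a K\"ahler surface when only the area and the genus are controlled.

Let $(M,\omega,J,\bar g)$ be a K\"ahler surface. Following Oh \cite{Oh}, a Lagrangian immersion $F$ is Hamiltonian stationary (HSL) if its area is critical under Hamiltonian deformations. If the mean curvature vector is written as $\vec H=JF_*\alpha^\sharp$, this says that the 1-form $\alpha$ is coclosed. The equation gives no bound on the harmonic part of $\alpha$, and most compactness theorems supply one by hypothesis. Chen and Ma \cite{CM1}, building on \cite{CL}, proved bubble tree convergence, with smooth limit components and no loss of area, when both the areas and the Willmore energies $\mathcal W=\frac14\int|\vec H|^2$ are bounded. Gao, Wang and Zhu \cite{GWZ} obtained a free boundary version under the same two bounds. The theorems in higher dimension \cite{CW,CM2} assume bounded total extrinsic curvature.

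Without a curvature bound, compactness is known for area minimizers, by Schoen and Wolfson \cite{SW}, and for Legendrian surfaces, by Pigati and Rivi\`ere \cite{PR}. In \cite{PR} a class of weak stationary Legendrian surfaces in a closed Sasakian 5-manifold is shown to be closed under varifold convergence in two cases: when the conformal class is controlled, and when the genus is bounded and a stronger stationarity condition holds, corresponding to the exactness of $*\alpha$. An example there shows that area can be lost in a collar. That work rests on a monotonicity formula which fails for Lagrangian surfaces without a Legendrian lift.

We assume no curvature bound, no lift and no control of the conformal structure. The limit consists of components $(S_i,P_i)$, which are closed Riemann surfaces with finitely many punctures, joined by necks $[0,T_n]\times\Sp^1$. A neck is \emph{thin} if the images of its circles shrink to points, and \emph{trivial} if its whole image shrinks to a point and carries no area. Precise definitions are in Section \ref{sec:tree}. On a cylinder with coordinates $(t,\theta)$, $\theta\in\R/2\pi\Z$, put
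\[
a=\frac1{2\pi}\int_{\{t\}\times\Sp^1}\alpha(\p_t)\,d\theta,\qquad
b(t)=\frac1{2\pi}\int_{\{t\}\times\Sp^1}\alpha(\p_\theta)\,d\theta .
\]
The \emph{flux} $a$ is independent of $t$. We call $a$ \emph{resonant} if $a^2/4$ is a positive integer. For positive integers $p,q$ with $4pq>a^2$, let
\[
\mathbf C_{p,q,a}(t,\theta)=e^{(-\nu+ia/2)t}\big(\sqrt q\,e^{ip\theta},\sqrt p\,e^{-iq\theta}\big),\qquad \nu=\sqrt{pq-a^2/4}.
\]
For $a=0$ these are the Schoen--Wolfson cones \cite{SW} and their covers. For $a\ne0$ they spiral into the vertex. A \emph{magnetic geodesic} is a curve with $\nabla_{c'}c'=\kappa Jc'$ for a constant $\kappa$.

\begin{thm}\label{main}
Let $K$ be a compact subset of a K\"ahler surface $M$, let $\Sigma$ be a closed connected oriented surface, and let $\delta>0$. Suppose that $F_n:(\Sigma,h_n)\to K$ are smooth branched conformal HSL immersions with uniformly bounded areas. Then a subsequence has a bubble tree decomposition such that, on each of the finitely many components, $F_n$ converges locally uniformly on $S_i\setminus P_i$ to a continuous map $f_i:S_i\to K$. Moreover:
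\begin{enumerate}
\item Each component is regular or collapsed.

On a \emph{regular} component the convergence is locally smooth, and $f_i$ is constant or a branched conformal HSL immersion of $S_i\setminus P_i$. In the second case, in a coordinate $e^{-t-i\theta}$ at a point of $P_i$, its mean curvature form tends to $a\,dt+b\,d\theta$ as $t\to\infty$, with $a\in\R$ and $b\in\Z$. If $a$ is not resonant, then in suitable holomorphic normal coordinates
\[
f_i=c\,\mathbf C_{p,q,a}+O(e^{-(\nu+\eta)t})\quad\text{in }C^1,\qquad p-q=b,\quad c,\eta>0 .
\]
If $a=b=0$, then $f_i$ is smooth at that point.

On a \emph{collapsed} component the Willmore energy of every open set tends to infinity, and $f_i(S_i)$ is a point or a finite union of compact arcs of magnetic geodesics.

\item Every neck is $\delta$-thin, and it is thin unless its fluxes $a_n$ converge to a resonant number.

\item A neck is trivial if it separates $\Sigma$, or if $(a_n,b_n(T_n/2))\to(a,0)$ with $|a|<2$.
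\end{enumerate}
\end{thm}

Collapsed components and spiral points do occur, the number $2$ in (3) is optimal, and a thin neck can fill the whole of $M$; see Section \ref{sec:last}. The description is incomplete only at resonant fluxes. There we do not determine the asymptotic shape of $f_i$, and we have not excluded an infinite chain of ever smaller bubbles inside a neck. This is the only reason for the parameter $\delta$.

Next we give conditions under which nothing is lost in the limit.

\begin{thm}\label{area}
In Theorem \ref{main}, assume in addition one of the following:
\begin{enumerate}
\item[(a)] $\Sigma$ is a sphere;
\item[(b)] there are $C_0$ and $\beta<\pi/2$ such that, for all $n$, all $T>0$ and every conformal embedding of $[-1,T+1]\times\Sp^1$ in $(\Sigma,h_n)$,
\begin{equation}\label{slope}
\mathcal W\big(F_n|_{[0,T]\times\Sp^1}\big)\le C_0+\beta T .
\end{equation}
\end{enumerate}
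Then all components are regular and all necks are trivial. The $f_i$ form a continuous map $F_\infty$ on a connected nodal surface, the images converge in Hausdorff distance and as varifolds, and
\[
\lim_{n\to\infty}\Area(F_n)=\Area(F_\infty),\qquad
\int\bar g(\vec H_\infty,J\nabla h)\,d\mu_\infty=0\quad\text{for all }h\in C^\infty_c(M).
\]
In case (a) each puncture of a nonconstant $f_i$ has $a=0$. In case (b) it has $b=0$ and $a^2\le2\beta/\pi$. The area identity can fail if $\beta=\pi/2$.
\end{thm}

If every $\beta>0$ is allowed in \eqref{slope}, with $C_0$ depending on $\beta$, then $F_\infty$ is smooth on each component. The case $\beta=0$ contains the theorem of \cite{CM1}. Case (a) concerns ambient metrics that are not Einstein, where HSL spheres need not be minimal \cite{CTU}. For spheres with a Legendrian lift it overlaps with \cite{PR}.

The main new tool is a small energy H\"older estimate that is uniform in the size of $\alpha$. In $\C^2$ the HSL equation becomes linear once $\alpha$ is given, a fact exploited by H\'elein and Romon \cite{HR}. In a curved target $dF$ solves a perturbed Helmholtz equation with frequency $|\alpha|/2$. We treat it by Morawetz's multiplier method, in the Morrey space form of Perthame and Vega \cite{PV}, and we adapt Kato's growth argument \cite{K} to rule out higher order poles of $\alpha$.

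Section \ref{sec:back} sets up the equations and the notion of convergence. Section \ref{sec:est} contains the estimates on discs and cylinders. Theorem \ref{main} is proved in Section \ref{sec:proof}. Theorem \ref{area} and the examples are in Section \ref{sec:last}.

\section{Background}\label{sec:back}

\subsection{Lagrangian immersions}
All maps take values in $K$, and constants may depend on the geometry of $M$ near $K$. For a branched HSL immersion we always assume that $\alpha$ is smooth across the branch points. By the removable singularity theorem of \cite{CM1}, this only says that the individual map has finite Willmore energy.

The oriented tangent planes of a Lagrangian immersion define a unit section $s$ of $F^*\Lambda^2T^{1,0}M$, and $\nabla s=i\alpha\otimes s$. This gives Dazord's formula $d\alpha=F^*\rho$ \cite{D}, where $\rho$ is the Ricci form up to a sign convention. By considering holonomy, it also gives
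\begin{equation}\label{hol}
\textstyle\oint_c\alpha\in2\pi\Z+O\big(\operatorname{length}(F\circ c)^2\big)
\end{equation}
for loops $c$ with short image.

In a conformal coordinate $x_1+ix_2$ put $X_j=\p_jF$, $X=(X_1,X_2)$ and $E(U)=\int_U|X|^2$, which is twice the area. The domain carries the Euclidean metric of the coordinate, and repeated indices are summed. The HSL equations are
\begin{equation}\label{sys}
\nabla_jX_j=\alpha_jJX_j,\qquad d\alpha=F^*\rho,\qquad \dv\alpha=0 .
\end{equation}
A \emph{solution} is a smooth pair $(F,\alpha)$ satisfying \eqref{sys}, with $F$ weakly conformal and $F^*\omega=0$. If $F$ is nonconstant on a connected domain, the zeros of $dF$ are isolated \cite{HW}, so $F$ is a branched conformal HSL immersion. For a local holomorphic function $h$ on $M$, \eqref{sys} gives
\begin{equation}\label{holo}
\Delta(h\circ F)-i\dv\big((h\circ F)\,\alpha\big)=\nabla dh(X_j,X_j).
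\end{equation}

Introduce the metric connection $D=\nabla-\frac12\alpha\otimes J$ and the function $\lambda=\frac14|\alpha|^2$. Differentiating \eqref{sys} and using $\nabla_jX_k=\nabla_kX_j$, we get
\[
D_jD_jX_k+\lambda X_k=(\p_k\alpha_j)JX_j+R(X_j,X_k)X_j .
\]
The curvature of $D$ is $O(|X|^2)$. Thus, with $v=|X|^2+|\p\alpha|$,
\begin{equation}\label{helm}
D_jD_jX+\lambda X=VX,\qquad |V|+|[D_1,D_2]|\le Cv .
\end{equation}
Put $T_{jk}=\langle D_jX,D_kX\rangle-\frac12\delta_{jk}(|DX|^2-\lambda|X|^2)$. Then
\begin{gather}
\tfrac12\Delta|X|^2=|DX|^2-\lambda|X|^2+O(v|X|^2),\label{boch}\\
\p_jT_{jk}=\langle VX,D_kX\rangle+\langle D_jX,[D_j,D_k]X\rangle+\tfrac12\p_k\lambda\,|X|^2
=O\big(v|X||DX|+v|\alpha||X|^2\big).\label{stress}
\end{gather}

\subsection{The harmonic part of the mean curvature form}
Let $\D_r(z)\subset\C$ be the disc of radius $r$ about $z$, $\D_r=\D_r(0)$ and $\D=\D_1$. A \emph{conformal disc} in a Riemann surface is a holomorphic embedding of $\D$.

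\begin{dfn}
A solution is \emph{$B$-admissible} if $\alpha=\re\phi+\gamma$, where $\phi$ is a holomorphic 1-form and, in every conformal disc, with $\phi=\Phi\,dz$,
\[
\int_\D|\gamma|\le B,\qquad |\Phi'(0)|\le B|\Phi(0)| .
\]
\end{dfn}

Applied to subdiscs, this gives $\int_{\D_r(z)}|\gamma|\le Br$ and a local Harnack inequality for $|\Phi|$.

\begin{lem}\label{adm}
Let $F$ be a branched conformal HSL immersion of a closed surface $\Sigma$, and let $\re\phi$ be the harmonic part of $\alpha$, with $\phi$ holomorphic. Let $Z$ be the zero set of $\phi$, or $Z=\emptyset$ if $\phi\equiv0$. Then $F$ is $B$-admissible on $\Sigma\setminus Z$, with $B$ depending only on $K$, the genus and a bound for the area.
\end{lem}

\begin{proof}
Let $u$ be a function on $\Sigma$, smooth except for finitely many logarithmic poles, such that the measure $d{*du}$ has total variation at most $1$. We claim that $\int_\D|du|\le C$ in every conformal disc. This is the truncation argument of \cite{BG}. Subtract a median of $u$ on $\D$ and put $u_k=\max(-k,\min(u,k))$. Testing with $u_k$ gives $\int_\Sigma|du_k|^2\le k$. By the Sobolev--Poincar\'e inequality $\int_\D u_k^4\le Ck^2$. Hence the set $\{|du|>s\}\subset\D$ has measure at most $ks^{-2}+Ck^{-2}$. The choice $k=s^{2/3}$ bounds this by $Cs^{-4/3}$, and the claim follows.

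Since $\alpha$ is coclosed, $\gamma=*d\psi$ with $d{*d\psi}=F^*\rho$. The claim bounds $\int_\D|\gamma|$.

If $\phi\not\equiv0$, take a conformal metric $h$ of curvature $0$ or $-1$ and put $u=\log|\phi|_h$. By the Poincar\'e--Lelong and Gauss--Bonnet formulas, the total variation of $d{*du}$ is bounded in terms of the genus. In a conformal disc in $\Sigma\setminus Z$ write $h=e^{2w}|dz|^2$. The disc lifts to a univalent map into the universal cover, so Koebe's distortion theorem gives $|dw|\le C$ on $\D_{1/2}$. Thus the harmonic function $\log|\Phi|=u+w+\text{const}$ has gradient bounded in $L^1(\D_{1/2})$, and hence at $0$.
\end{proof}

On a cylinder we write $\zeta=t+i\theta$, $\phi=\Phi\,d\zeta$ and $E(t)=E([t-1,t+1]\times\Sp^1)$. To avoid adjustments at the ends, the hypotheses of our cylinder estimates are understood to hold on a cylinder longer by a fixed amount. For an admissible solution on $[0,T]\times\Sp^1$ with $\phi\not\equiv0$, the holomorphic function $\Phi'/\Phi$ is bounded. Its Fourier expansion gives
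\begin{equation}\label{neckform}
\Phi'/\Phi=k+O(e^{-t}+e^{t-T}),\qquad \Phi=c\,e^{k\zeta}\exp O(e^{-t}+e^{t-T}),
\end{equation}
where $k\in\Z$, $|k|\le B$ and $c\neq0$. The case $T=\infty$ shows that $\phi$ is meromorphic at a puncture.

\subsection{Bubble tree convergence}\label{sec:tree}

\begin{dfn}
A \emph{bubble tree decomposition} of $(\Sigma,h_n)$ consists of finitely many closed connected Riemann surfaces $S_i$ with finite subsets $P_i$, the \emph{components}, and finitely many sequences of disjoint conformal cylinders $Q_n=[0,T_n]\times\Sp^1\subset\Sigma$, the \emph{necks}. For each neck either $T_n\to\infty$, or $T_n=\infty$ and $Q_n$ is a punctured disc. What remains of $\Sigma$ after removing the necks and these punctures is identified with the complement in $\bigsqcup S_i$ of fixed coordinate discs about the points of $P_i$. The identification is continued along each half of a neck by the cylindrical coordinates of these discs. The conformal structures of $h_n$ are required to converge locally smoothly to that of $S_i\setminus P_i$.
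\end{dfn}

We use the Deligne--Mumford compactness theorem in the following form (see \cite[Chapter IV]{H}). A sequence of closed Riemann surfaces of fixed genus, with a fixed number of at least three marked points, has a subsequence with a bubble tree decomposition in which the marked points are the punctures of the infinite necks. Local holomorphic coordinates on $S_i\setminus P_i$ are then smooth limits of holomorphic coordinates for $h_n$.

If $t_n\to\infty$ and $T_n-t_n\to\infty$, we may \emph{insert a component at $t_n$}. This means cutting the neck in two and adding the sphere $\R\times\Sp^1\cup\{\pm\infty\}$, with coordinate $t-t_n$.

Put $Q_n^R=[R,T_n-R]\times\Sp^1$. A neck is \emph{$\delta$-thin} if
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{R\le t\le T_n-R}\diam F_n(\{t\}\times\Sp^1)\le\delta,
\]
and \emph{thin} if this holds with $\delta=0$. It is \emph{trivial} if
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\big(\diam F_n(Q_n^R)+\Area(F_n|_{Q_n^R})\big)=0 .
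\]
Infinite necks count as separating.

\section{Small Energy Regularity and Isolated Singularities}\label{sec:est}

\subsection{Estimates on discs}
We begin with the case in which $\alpha$ is controlled.

\begin{lem}\label{basic}
Let $(F,\alpha)$ be a solution on $\D$ with $\int_{\D_r(z)}|\alpha|\le Br$ for all subdiscs. There is $\eps_0(B)>0$ such that, if $E=E(\D)\le\eps_0$, then
\[
|\nabla^lX|\le C_l\sqrt E,\qquad|\p^l\alpha|\le C_l\qquad\text{on }\D_{1/2},\quad l\ge0 .
\]
Smallness of $E$ is not needed if the constants may depend on $\sup|X|$.
\end{lem}

\begin{proof}
Suppose that $|X|$ is bounded. Then $\alpha$ is bounded in $L^1$ and has bounded curl and zero divergence, so it is bounded in $W^{1,s}_{loc}$ for all $s<\infty$. Bootstrapping in \eqref{sys} bounds all derivatives of $F$ and $\alpha$. The linear system \eqref{helm} then gives the estimate for $X$.

In general, let $z_0$ maximize $(\frac34-|z|)|X(z)|$. If the maximum exceeds $2$, then $|X|\le2|X(z_0)|$ on the disc of radius $1/|X(z_0)|$ about $z_0$. Rescale this disc to unit size. The hypothesis is scale invariant, so the first case gives $1\le C\sqrt E$, which is false for small $\eps_0$. Thus $|X|\le16$ on $\D_{5/8}$, and the first case applies.
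\end{proof}

In the next estimate neither the threshold nor the H\"older bound depends on the size of $\phi$.

\begin{prop}\label{unif}
There are $\eps_1,C>0$, depending only on $B$ and $K$, with the following property. If a $B$-admissible solution on $\D$ has $E=E(\D)\le\eps_1$, and $\Lambda=|\Phi(0)|$, then on $\D_{1/2}$
\[
[F]_{C^{1/2}}\le C\sqrt E,\qquad |X|^2\le C(1+\Lambda)E,\qquad|\gamma|+|\p\gamma|\le C(1+\Lambda E).
\]
\end{prop}

\begin{proof}
If $\phi\not\equiv0$, then $\Lambda^{-1}\int\phi$ is a holomorphic coordinate, with uniform bounds, on discs of a fixed radius centered in $\D_{1/2}$. So we may assume that $\phi=\Lambda\,dz$, and also that the solution is smooth on $\overline\D$. Put
\[
m=\sup\{r^{-1}E(\D_r(z)):\D_r(z)\subset\D\}\ \ge E .
\]
We first show that
\begin{equation}\label{half}
\sup_{r\le1}r^{-1}E(\D_r)\le CE+\tfrac12m .
\end{equation}
For $\Lambda$ below any fixed $\Lambda_0$, both \eqref{half} and the proposition follow from Lemma \ref{basic}. So let $\Lambda$ be large.

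\smallskip
\noindent{\bf Step 1} - {\it Pointwise bounds.}
Lemma \ref{basic} applies on discs of radius $1/\Lambda$, with $B+\pi$ in place of $B$. For $z\in\D_{7/8}$ it gives
\begin{equation}\label{wave}
|\alpha(z)|\le C\Lambda,\qquad |X(z)|^2+\Lambda^{-2}|\nabla X(z)|^2\le C\Lambda^2E(\D_{1/\Lambda}(z)).
\end{equation}
Integration in $z$ gives $\int_{\D_{7/8}}|DX|^2\le C\Lambda^2E$. Write $F^*\rho=\varrho\,dx_1\wedge dx_2$. By \eqref{wave}, $|\varrho|\le C\Lambda^2E$ and $|\p\varrho|\le C\Lambda^2m$ on $\D_{7/8}$.

Near $\overline\D_{3/4}$, the form $\gamma$ is the convolution of a cutoff of $\varrho$ with a kernel homogeneous of degree $-1$, plus a harmonic form bounded in $L^1$. Split the kernel at radius $1/\Lambda$. For $\gamma$, both parts are at most $C\Lambda E$. For $\p\gamma$, the inner part is at most $C\Lambda^{-1}\sup|\p\varrho|\le C\Lambda m$. The outer part is at most $C\sum r^{-2}\cdot mr\le C\Lambda m$, the sum being over dyadic $r\ge1/\Lambda$. Thus on $\D_{3/4}$
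\begin{equation}\label{point}
|\gamma|\le C(1+\Lambda E),\qquad|\p\gamma|\le C(1+\Lambda m),\qquad |X|^2\le C\Lambda m .
\end{equation}
In particular $v\le C(1+\Lambda m)$, and $\lambda\ge\Lambda^2/16$ if $\eps_1$ is small and $\Lambda_0$ is large.

\smallskip
\noindent{\bf Step 2} - {\it The multiplier.}
Let $1/\Lambda\le r\le1/8$. Put $w=(|z|^2+r^2)^{1/2}$ and $U=\chi\nabla w$, where $\chi\ge0$ is a cutoff supported in $\D_{3/4}$ and equal to $1$ on $\D_{1/2}$. Then
\[
|U|\le C,\qquad|\dv U|\le C\Lambda,\qquad|\Delta\dv U|\le Cw^{-3}.
\]
The Hessian of $w$ is positive, and is at least $1/(12r)$ on $\D_{2r}$. By \eqref{stress} and Step 1,
\[
\Big|\int T_{jk}\p_jU_k\Big|\le C(1+\Lambda m)\Lambda E .
\]
On the other hand, \eqref{boch} gives
\[
\int T_{jk}\p_jU_k=\int\p_jU_k\langle D_jX,D_kX\rangle-\frac14\int|X|^2\Delta\dv U+O\big((1+\Lambda m)\Lambda E\big).
\]
The terms containing $\p\chi$ are $O(\Lambda^2E)$, and $\int w^{-3}|X|^2\le Cm/r^2$ by a dyadic decomposition. Hence
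\[
\frac1r\int_{\D_{2r}}|DX|^2\le C\Lambda^2E(1+m)+Cm/r^2 .
\]
Next multiply \eqref{boch} by a cutoff for $\D_r\subset\D_{2r}$. This gives
\[
\frac{\Lambda^2}{16}E(\D_r)\le\int_{\D_{2r}}|DX|^2+Cm/r+C(1+\Lambda m)E .
\]
Combining the last two inequalities,
\begin{equation}\label{mor}
r^{-1}E(\D_r)\le CE(1+m)+Cm(\Lambda r)^{-2}.
\end{equation}

Let $L\ge2$ and $\Lambda_0\ge8L$. For $r\le L/\Lambda$ we have $r^{-1}E(\D_r)\le C\Lambda E(\D_{L/\Lambda})$. This is obvious for $r\ge1/\Lambda$ and follows from \eqref{wave} for smaller $r$. Use \eqref{mor} at radii $r\ge L/\Lambda$, and the trivial bound for $r\ge1/8$. We obtain
\[
\sup_{r\le1}r^{-1}E(\D_r)\le CLE+C(LE+L^{-1})m .
\]
Choosing $L$ large and then $\eps_1$ small proves \eqref{half}.

\smallskip
\noindent{\bf Step 3} - {\it Absorption.}
Put $d(z)=1-|z|$ and let $N<\infty$ be the supremum of $d(z)r^{-1}E(\D_r(z))$ over $z\in\D$ and $r\le d(z)/2$. Rescale $\D_{d(z)/4}(z)$ to unit size. The quantity $m$ of the rescaled solution is at most $N/3$. So \eqref{half} gives
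\[
d(z)r^{-1}E(\D_r(z))\le CE+\tfrac23N\qquad\text{for }r\le d(z)/4,
\]
and for larger $r$ the left side is at most $4E$. Therefore $N\le CE$. Morrey's lemma gives the H\"older bound. The other bounds follow from \eqref{point} on discs of radius $1/4$ centered in $\D_{1/2}$.
\end{proof}

\subsection{Cylinders on which $\alpha$ is large}
Norms and inner products of sections over a cylinder are now those of $L^2(\{t\}\times\Sp^1)$. For a section $Y$ put
\[
\cE_Y(t)=\|D_tY\|^2-\|D_\theta Y\|^2+\int_{\Sp^1}\lambda|Y|^2 .
\]

\begin{prop}\label{large}
There are $\eps_2,c,C>0$, depending only on $B$ and $K$, with the following property. Suppose that a $B$-admissible solution on $I\times\Sp^1$ satisfies
\[
E(t)\le\eps_2,\qquad|\Phi|\ge1/\eps_2,\qquad|\Phi'/\Phi-k|\le\eps_2
\]
for an integer $k\ge1$.
\begin{enumerate}
\item[(a)] If $I=[0,T]$, then $E(t)\le C(e^{-ct}+e^{-c(T-t)})$.
\item[(b)] If $I=[0,\infty)$ and the energy is finite, then $F$ is constant.
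\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{unif}, $|X|^2+|\gamma|+|\p\gamma|\le C\eps_2|\Phi|$. So $\lambda$ is comparable to $|\Phi|^2$, and $\p_t\lambda\ge\frac32\lambda$ if $\eps_2$ is small. Let $Y$ be the pair of derivatives of $F$ along the frame dual to $(\re\phi,\im\phi)$, so that $|Y|=|X|/|\Phi|$. In the local coordinate $\int\phi$, equation \eqref{helm} is an equation for $Y$, and $\p\alpha=\p\gamma$. Transforming back to $\zeta$, we get, with a new $V$,
\begin{equation}\label{Y}
D_t^2Y+D_\theta^2Y+\lambda Y=VY,\qquad|V|+|[D_t,D_\theta]|\le C\eps_2\sqrt\lambda .
\end{equation}
Put $N=\|Y\|^2$, $G=\int_{\Sp^1}\lambda|Y|^2$ and $H=\|DY\|^2$. Then $G$ is comparable to $\|X\|^2$, and
\[
\cE_Y'\ge\tfrac32G-C\eps_2(G+H),\qquad \tfrac12N''=H-G+O(\eps_2G).
\]
The second relation, multiplied by a cutoff, gives $\int_t^{t+1}H\le C\int_{t-1}^{t+2}G$. The function $\Psi=\cE_Y+\frac14N'$ satisfies
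\[
\Psi'\ge\tfrac14(G+H)\ge c|\Psi| .
\]

(a) The function $\Psi$ is monotone and $\int_t^{t+1}|\Psi|\le C$, so $\Psi$ is bounded. Then $\Psi'\ge c|\Psi|$ gives $|\Psi|\le C(e^{-ct}+e^{-c(T-t)})$. Finally $E(t)\le C(\Psi(t+1)-\Psi(t-1))$.

(b) Now $\Psi$ is nondecreasing and integrable, so
\begin{equation}\label{neg}
\cE_Y\le-\tfrac14N' .
\end{equation}
For $\tau\ge1$ put $\varphi=8\tau e^{t/8}$ and $W=e^\varphi Y$. Then $\varphi''=\varphi'/8$, and
\[
D_t^2W+D_\theta^2W+(\lambda+\varphi'^2)W=2\varphi'D_tW+(V+\varphi'/8)W .
\]
Define
\[
\mathcal K=\cE_W+(\varphi'^2-e^{t/2})\|W\|^2=e^{2\varphi}\big(\cE_Y+\varphi'N'+(2\varphi'^2-e^{t/2})N\big).
\]
Differentiating the first expression,
\begin{align*}
\mathcal K'={}&4\varphi'\|D_tW\|^2+\int_{\Sp^1}\big(\p_t\lambda+\tfrac14\varphi'^2-\tfrac12e^{t/2}\big)|W|^2\\
&+2\big\langle(V+\varphi'/8-e^{t/2})W,D_tW\big\rangle-2\big\langle D_\theta W,[D_t,D_\theta]W\big\rangle .
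\end{align*}
Put $\tilde G=\int_{\Sp^1}(\lambda+\varphi'^2)|W|^2$. For large $t$ we have $e^{t/2}\le\sqrt\lambda$, so the integral above is at least $\tilde G/4$. Wherever $\mathcal K\ge0$ we have $\|D_\theta W\|\le\|D_tW\|+\tilde G^{1/2}$. There, by \eqref{Y}, the last two terms are bounded by
\[
C\tilde G^{1/2}\|D_tW\|+C\eps_2\tilde G\le\varphi'\|D_tW\|^2+C(\eps_2+1/\varphi')\tilde G .
\]
Since $\varphi'\ge e^{t/8}$, there is $t_0$, independent of $\tau$, beyond which $\mathcal K\ge0$ implies $\mathcal K'\ge0$.

Suppose that $N(t_1)>0$ for some $t_1\ge t_0$. Fix $\tau$ so large that $\mathcal K(t_1)>0$. Then $\mathcal K>0$ for all $t\ge t_1$, and \eqref{neg} gives
\[
0<(\varphi'-\tfrac14)N'+(2\varphi'^2-e^{t/2})N .
\]
The last coefficient is eventually negative. So $N'>0$ for large $t$, which contradicts the integrability of $N$. Thus $dF=0$ for $t\ge t_0$, and $F$ is constant.
\end{proof}

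\subsection{Cylinders on which $\alpha$ is bounded}
Consider a nonconstant solution on $I\times\Sp^1$ with $|\alpha|\le B'$ and with $E(t)$ small in terms of $B'$. Constants may now depend on $B'$. Lemma \ref{basic} gives $|\nabla^lX|\le C_l\sqrt{E(t)}$. By \eqref{hol}, $b(t)$ is within $CE(t)$ of a fixed integer $b$, the \emph{index}. The \emph{action} $\sigma$ is the integral of $\omega$ over a small disc bounded by $F(\{t\}\times\Sp^1)$. It is independent of $t$ because $F^*\omega=0$, and $|\sigma|\le CE(t)$.

The function $\alpha(\p_t)-i\alpha(\p_\theta)$ solves a Cauchy--Riemann equation whose right side is $O(E(t))$ in $C^1$. Integrating this equation on each nonzero Fourier mode and using interior estimates, we get
\begin{equation}\label{hat}
v+|\alpha-a\,dt-b\,d\theta|\le C\hat E(t),\qquad \hat E(t):=e^{-\operatorname{dist}(t,\p I)}+\int_Ie^{-|t-s|}E(s)\,ds .
\end{equation}
Since $\cE_X=2\int_{\Sp^1}T_{tt}$, \eqref{stress} gives
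\begin{equation}\label{cons}
|\cE_X|\le CE(t),\qquad|\cE_X'|\le C\hat E(t)E(t).
\end{equation}

The model operator is $L=\Delta-i(a\p_t+b\p_\theta)$. It multiplies $e^{\xi t+ik\theta}$ by
\begin{equation}\label{symb}
(\xi-ia/2)^2-\nu_k^2,\qquad\nu_k^2=k(k-b)-a^2/4 .
\end{equation}
Let $\mu=\mu(a,b)$ be the least positive real value of $\nu_k$, $k\in\Z$.

\begin{lem}\label{lin}
Fix $a\in\R$ and $b\in\Z$. Consider nonconstant solutions $F_j$ on cylinders exhausting $\R\times\Sp^1$, with $|\alpha_j|\le B'$, fluxes tending to $a$, index $b$, and
\[
E_j(0)\to0,\qquad E_j(t)\le e^{\mu|t|}E_j(0).
\]
No such sequence satisfies any one of the following conditions:
\begin{enumerate}
\item[(i)] $b=0$ and $|a|<2$;
\item[(ii)] $a=0$ and all actions vanish;
\item[(iii)] $a\ne0$ is not resonant and $\cE_{X_j}(0)=o(E_j(0))$.
\end{enumerate}
\end{lem}

\begin{proof}
Take holomorphic normal coordinates at $F_j(0,0)$. By Lemma \ref{basic}, a subsequence of $F_j/\sqrt{E_j(0)}$ converges locally smoothly to a nonconstant weakly conformal map $u:\R\times\Sp^1\to\C^2$. The forms $\alpha_j$ converge to a bounded harmonic form, which must be $a\,dt+b\,d\theta$. So $Lu=0$ and $|du|\le Ce^{\mu|t|/2}$. By \eqref{symb}, the expansion $u=\sum u_k(t)e^{ik\theta}$ contains only modes with $\nu_k^2\le0$.

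In case (i) only $k=0$ remains. In case (ii) the remaining nonzero $k$ all have the same sign, and the action $\pi\sum k|u_k|^2$ of $u$ vanishes, so again only $k=0$ remains. In both cases $\p_\theta u=0$, and $u$ is constant by conformality. In case (iii) all remaining modes have $\nu_k^2<0$. Writing $du=\sum Y_k(t)e^{ik\theta}$, we get
\[
0=\cE_{du}(0)=2\pi\sum\big(|D_tY_k|^2-\nu_k^2|Y_k|^2\big)\big|_{t=0}.
\]
So the Cauchy data of $du$ vanish, and $u$ is constant. Each case is a contradiction.
\end{proof}

\begin{prop}\label{bdd}
Fix $B'$, $a\in\R$ and $b\in\Z$.
\begin{enumerate}
\item[(a)] Suppose that $a=0$, or that $b=0$ and $|a|<2$. There are $\eps,C>0$ with the following property. If a solution on $[0,T]\times\Sp^1$, $T\le\infty$, has $|\alpha|\le B'$, $E(t)\le\eps$, flux within $\eps$ of $a$, index $b$, and zero action in case $b\ne0$, then $E(t)\le C(e^{-\mu t}+e^{-\mu(T-t)})$.
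\item[(b)] If $a$ is not resonant, there is $\eps(a,B')>0$ such that every nonconstant solution on $\R\times\Sp^1$ with $|\alpha|\le B'$ and flux $a$ has energy at least $\eps(a,B')$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) It suffices to treat finite $T$. Take counterexamples with $\eps=1/j$ and $C=j$, and let $t_j$ maximize $E_j(t)/(e^{-\mu t}+e^{-\mu(T_j-t)})$. Then $t_j\to\infty$ and $T_j-t_j\to\infty$. The translates by $t_j$ contradict Lemma \ref{lin} (i) or (ii).

(b) Take counterexamples with total energies tending to $0$ and a common index. Translate so that $E_j(t)$ is largest at $t=0$. The action vanishes, and $\cE_{X_j}\to0$ at infinity, because the energy is finite. By \eqref{cons},
\[
|\cE_{X_j}(0)|\le CE_j(0)\int_\R\hat E_j=o(E_j(0)).
\]
This contradicts Lemma \ref{lin} (ii) or (iii).
\end{proof}

We can now describe isolated singularities.

\begin{prop}\label{ends}
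Let $(F,\alpha)$ be a nonconstant admissible solution of finite energy on a punctured disc. Then $F$ extends continuously to the puncture and behaves there as stated for regular components in Theorem \ref{main} (1).
\end{prop}

\begin{proof}
Use the coordinates $(t,\theta)\in[0,\infty)\times\Sp^1$, in which $E(t)\to0$. By \eqref{neckform} and Proposition \ref{large} (b), $\Phi$ is bounded. By Proposition \ref{unif}, so is $\alpha$. The function $\hat E$ is integrable and tends to $0$, so $\alpha\to a\,dt+b\,d\theta$ by \eqref{hat}. The action is zero.

Suppose that $a\ne0$. While $F$ stays in a holomorphic chart, the average $\bar F$ over $\theta$ satisfies $\bar F''-ia\bar F'=O(\hat E)$, by \eqref{holo} and \eqref{hat}. Hence
\[
|a|\,|\bar F(t_2)-\bar F(t_1)|\le|\bar F'(t_1)|+|\bar F'(t_2)|+C\int_{t_1}^{t_2}\hat E .
\]
So $F$ eventually stays in one chart and converges. This settles the resonant case.

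Now let $a$ be nonresonant, possibly $0$. We claim that $E(t)\le Ce^{-\mu t}$. If not, let $t_j$ maximize $E(t)/(e^{-\mu t}+1/j)$. The maxima tend to infinity, so $t_j\to\infty$. We have $E(t_j+s)\le e^{\mu|s|}E(t_j)$, and $E(t)\le E(t_j)$ for $t\ge t_j$. By \eqref{cons},
\[
|\cE_X(t_j)|\le CE(t_j)\int_{t_j}^\infty\hat E=o(E(t_j)).
\]
This contradicts Lemma \ref{lin} (ii) or (iii), and proves the claim. So $F$ has a limit. In holomorphic normal coordinates at the limit point, \eqref{holo} and \eqref{hat} give, for some $\eta>0$,
\begin{equation}\label{pert}
|LF|\le Ce^{-\eta t}|\p F| .
\end{equation}

Note that $\nu_k=|k-b/2|+O(1/|k|)$. So if $s\in\frac14+\Z$ is large and $\re\xi=-s$, the symbol \eqref{symb} has modulus at least $c(|\xi|+|k|)$, with $c$ independent of $s$. By Plancherel's theorem, on the whole cylinder,
\[
\|e^{st}\p w\|_{L^2}\le C\|e^{st}Lw\|_{L^2}.
\]
If $F$ decayed faster than every exponential, we could apply this to $w=\chi F$, where $\chi$ vanishes for $t\le t_0$ and equals $1$ for $t\ge t_0+1$. For large $t_0$ the right side of \eqref{pert} is absorbed. Letting $s\to\infty$ would give $\p F=0$ for $t>t_0+1$, which is impossible. Hence $\nu=\sup\{s:e^{st}\p F\in L^2\}$ is finite and positive.

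Choose $s\in(\nu,\nu+\eta)$ so that $(\nu,s]$ contains no $\nu_k$. By \eqref{pert} and the Fourier transform, there is $w$ with $Lw=LF$ for large $t$ and $e^{st}w\in W^{2,2}$. Expanding $F-w$ in Fourier series and using interior estimates gives $F=u+O(e^{-st})$ in $C^1$, where $Lu=0$ and $u$ consists of the modes with $\nu_k=\nu$. By the definition of $\nu$, $u\ne0$. These modes are $k=p$ and $k=-q$, where $p,q>0$, $p-q=b$ and $\nu^2=pq-a^2/4$. Thus
\[
u=e^{(-\nu+ia/2)t}(e^{ip\theta}v_1+e^{-iq\theta}v_2),\qquad v_1,v_2\in\C^2 .
\]
As the leading term of $F$, the map $u$ is conformal and Lagrangian. So $\p_tu$ and $\p_\theta u$ are Hermitian orthogonal. This forces $v_1$ and $v_2$ to be Hermitian orthogonal with $p|v_1|^2=q|v_2|^2$. After a unitary change of coordinates, $u=c\,\mathbf C_{p,q,a}$.

If $a=b=0$, then $\alpha$ and $X$ decay exponentially in $t$. On the disc they therefore lie in $L^s$ for some $s>2$. Then \eqref{sys} holds weakly across the puncture, and elliptic bootstrapping shows that $F$ and $\alpha$ are smooth.
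\end{proof}

\section{Bubble Tree Convergence: Proof of Theorem \ref{main}}\label{sec:proof}

We pass to subsequences without comment. Let $\phi_n$, $\gamma_n$ and $B$ be as in Lemma \ref{adm}.

\smallskip
\noindent{\bf Step 1} - {\it Marked points.}
Let $\eps>0$. Remove from $\Sigma$ the set $Z$ of Lemma \ref{adm} and three more points, and give the rest its complete hyperbolic metric. Consider the closed metric balls of radius at most $1$ on which $F_n$ has energy at least $\eps$. Choose disjoint such balls one after another, each with radius at most twice the infimum of the radii still available. The process stops after a number of steps bounded independently of $n$. Let $Z_n$ consist of the removed points and the centers of the chosen balls.

A ball $B_r(x)$ with $r\le1$ and energy at least $\eps$ meets a chosen ball of radius at most $2r$. So $B_{3r}(x)$ meets $Z_n$. Now take a conformal disc in $\Sigma\setminus Z_n$ and apply Koebe's theorems to its lift to the universal cover. For an absolute constant $s>0$, the subdisc $\D_s$ lies in a ball $B_r(x)$, $r\le1$, such that $B_{3r}(x)$ lies in the disc. Therefore
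\[
E(\D_s)<\eps\qquad\text{for every conformal disc in }\Sigma\setminus Z_n .
\]

Apply Deligne--Mumford compactness to $(\Sigma,h_n,Z_n)$. By covering, $E_n(t)\le C\eps$ on all necks. Fix $\eps$ so small that Proposition \ref{unif} applies on components and necks, that $C\eps\le\eps_2$, and that the H\"older estimate makes every neck $\delta$-thin.

On each component $(S,P)$, including those inserted below, $F_n$ is locally bounded in $C^{1/2}\cap W^{1,2}$. So it converges locally uniformly on $S\setminus P$ to a map $f$ of finite energy. By the Harnack inequality, either $\phi_n$ is locally bounded on $S\setminus P$, or $|\phi_n|\to\infty$ locally uniformly. We call the component regular in the first case and collapsed in the second.

\smallskip
\noindent{\bf Step 2} - {\it Regular components.}
By Proposition \ref{unif} and Lemma \ref{basic}, $(F_n,\alpha_n)$ converges locally smoothly to an admissible solution. If $f$ is nonconstant, Proposition \ref{ends} applies at each point of $P$.

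\smallskip
\noindent{\bf Step 3} - {\it Collapsed components.}
Since $\gamma_n$ is locally bounded in $L^1$, the Willmore energy of every open set tends to infinity. There are $\Lambda_n\to\infty$ such that $\phi_n/\Lambda_n$ converges to a nowhere vanishing holomorphic form $\phi$ on $S\setminus P$. By \eqref{neckform}, $\phi$ is meromorphic on $S$. Use local coordinates with $\phi=d(x+iy)$. Divide \eqref{holo} by $\Lambda_n$ and pass to the limit in distributions. This gives $\p_xf=0$. So locally $f=c(y)$ with $c\in W^{1,2}$.

The flow of $\p_x$ is defined for all time outside finitely many trajectories, and it preserves the finite measure $|df|^2dx\,dy$. By Poincar\'e's theorem, almost every point for this measure is recurrent and has $c'(y)\ne0$. At such a point, $c(\tilde y)\ne c(y)$ for all $\tilde y\neq y$ near $y$. Since $f$ is constant on the trajectory, the trajectory must return at the same height $y$, and so it is closed. The closed trajectories fill finitely many maximal flat cylinders $(\R/\ell\Z)\times I$, because their core curves are disjoint, essential and pairwise nonhomotopic in $S\setminus P$ (see \cite[\S9]{St}). Thus $df=0$ almost everywhere outside these cylinders.

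Fix one of them, and shrink $I$ for the moment so that $c(I)$ lies in a holomorphic chart. Normalize $\int\phi_n$ to have period $\ell$. This gives holomorphic coordinates for $h_n$, converging to $x+iy$, in which $\phi_n$ has constant coefficient. Let a bar denote the average over $x$. The number $\kappa_n=\overline{\alpha_n(\p_y)}$ is independent of $y$, since $\dv\alpha_n=0$. For $G_n=h\circ F_n$ with $h$ holomorphic,
\[
\overline{G_n\alpha_n(\p_y)}=\kappa_n\bar G_n+\overline{(G_n-\bar G_n)\gamma_n(\p_y)} .
\]
The last term tends to $0$ in $L^1$, because $G_n-\bar G_n\to0$ uniformly. Averaging \eqref{holo} therefore gives, in distributions,
\[
\bar G_n''-i\kappa_n\bar G_n'=\overline{\nabla dh(\p_jF_n,\p_jF_n)}+o(1).
\]
If $|\kappa_n|\to\infty$, then $c$ is constant. Otherwise let $\kappa_n\to\kappa$, and let $\overline{\p_jF_n^k\,\p_jF_n^l}$ converge to complex measures $Q^{kl}$ on $I$. Taking $h=z^k$ and $h=z^kz^l$, we get
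\begin{align*}
(c^k)''-i\kappa(c^k)'&=-\Gamma^k_{rs}Q^{rs},\\
(c^kc^l)''-i\kappa(c^kc^l)'&=2Q^{kl}-c^l\,\Gamma^k_{rs}Q^{rs}-c^k\,\Gamma^l_{rs}Q^{rs}.
\end{align*}
Expand the second line by the product rule and subtract the multiples of the first. The result is $Q^{kl}=(c^k)'(c^l)'$. So $\nabla_{c'}c'=\kappa Jc'$, with the same $\kappa$ on the whole cylinder.

In particular $|c'|$ is constant. Since the energy is finite, either $c$ is constant or $I$ is bounded. So $f$ is Lipschitz for the flat metric $|\phi|$, and it is constant near each pole, the poles being at infinite distance. Hence $f$ extends continuously to $S$. It is locally constant off the closures of the cylinders of finite height. Its image is therefore a point or the union of the corresponding closed arcs. This proves (1).

We record a special case. If $S\setminus P=\R\times\Sp^1$ and $\phi$ is a multiple of $e^{k\zeta}d\zeta$, there is no maximal cylinder of finite height, so $f$ is constant.

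\smallskip
\noindent{\bf Step 4} - {\it Refining the necks.}
Call a neck \emph{tame} if $\Phi_n$ is uniformly bounded on it. Call it \emph{wild} if $\lim_{R\to\infty}\liminf_n\inf_{Q_n^R}|\Phi_n|=\infty$. By \eqref{neckform}, $|\Phi_n|$ is comparable to $|c_n|e^{kt}$, where $k\le-1$ on an infinite neck. If a neck is neither tame nor wild, then $k\ne0$, and the point $t_n$ with $|c_n|e^{kt_n}=1$ moves away from both ends. Inserting a component at $t_n$ splits the neck into a tame one and a wild one. So we may assume that every neck is tame or wild.

A wild neck is thin. Otherwise, translates centered at suitable $t_n$ would converge to a nonconstant map, contrary to the special case in Step 3.

On a tame neck $|\alpha_n|\le B'$ by Proposition \ref{unif}, and the fluxes converge to some $a$. Suppose that $a$ is not resonant. If
\begin{equation}\label{van}
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{R\le t\le T_n-R}E_n(t)=0
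\end{equation}
fails, then suitable translates converge smoothly to a nonconstant solution on $\R\times\Sp^1$ with flux $a$. Insert it as a component. By Proposition \ref{bdd} (b) it has energy at least $\eps(a,B')$, and the two new necks have the same $a$ and $B'$. So after finitely many insertions \eqref{van} holds on every tame neck with nonresonant limit flux. These necks are thin, which proves (2).

\smallskip
\noindent{\bf Step 5} - {\it Trivial necks.}
By Proposition \ref{unif}, the image of $[t,t+\frac12]\times\Sp^1$ has diameter at most $C\sqrt{E_n(t)}$. So a neck is trivial if $E_n(t)$ decays exponentially, uniformly in $n$, with the distance from its ends.

On a wild neck with $k\ne0$ this decay follows from Proposition \ref{large} (a), applied on $Q_n^R$ for a large fixed $R$, after replacing $\zeta$ by $-\zeta$ if necessary. On a wild neck with $k=0$ we have $|\oint\phi_n|\to\infty$. Such a neck does not separate. Moreover $|a_n|+|b_n(T_n/2)|\to\infty$, because the periods of $\gamma_n$ and $*\gamma_n$ are bounded. So it satisfies neither hypothesis of (3).

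If a tame neck has $(a_n,b_n(T_n/2))\to(a,0)$ with $|a|<2$, then \eqref{van} holds and the index is $0$. Proposition \ref{bdd} (a) gives the decay.

Finally, consider a tame separating neck. The divergence theorem gives $a_n=0$, so \eqref{van} holds and the actions $\sigma_n$ tend to $0$. Cut $\Sigma$ along a circle of the neck, and close up one side by a small disc in $M$. This gives an integral 2-cycle of bounded area, in a fixed compact neighborhood of $K$, on which $\omega$ has integral $\pm\sigma_n$. Such cycles represent only finitely many real homology classes. Hence $\sigma_n=0$ for large $n$. The indices are bounded, and Proposition \ref{bdd} (a) again gives the decay. This proves (3) and the theorem. \qed

\section{The Area Identity, and Tori in $\C^2$, $\mathbb T^4$ and $\mathbb{CP}^2$}\label{sec:last}

\begin{proof}[Proof of Theorem \ref{area}]
In case (a), $\phi_n=0$, so all components are regular. All necks separate, so they are trivial and have zero flux.

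In case (b), \eqref{slope} bounds the Willmore energy on small annuli in the components and on unit pieces of the necks. So all components are regular and all necks are tame. Infinite necks are trivial, with zero flux and, by \eqref{slope}, zero index. On a finite neck, the Cauchy--Schwarz inequality gives
\[
\frac\pi2\int_0^{T_n}\big(a_n^2+b_n(t)^2\big)\,dt\le C_0+\beta T_n .
\]
So the limit flux satisfies $a^2<1$, and \eqref{van} holds. The index $b$ is then defined, and $a^2+b^2\le2\beta/\pi<1$. Thus $b=0$, and the neck is trivial by Theorem \ref{main} (3). Up to sign, these $a$ and $b$ are the ones at the adjacent punctures.

In both cases the convergence is smooth on the components and the necks are trivial. This gives the continuity of $F_\infty$, the Hausdorff and varifold convergence, and the area identity. The vanishing of the first variation along $J\nabla h$ passes to varifold limits. At each puncture $\alpha$ is bounded and $X$ decays exponentially in cylindrical coordinates. So $\vec H_\infty$ is integrable and the punctures contribute no boundary terms, which gives the stated formula. The last assertion is Example \ref{fill}.
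\end{proof}

\begin{ex}[Collapse]
On $(\R/2\pi\Z)^2$, the maps $F_n=(e^{ix},n^{-1}e^{iny})$ are conformal HSL immersions into $\C^2$ of area $4\pi^2$. The conformal structure is fixed, and the limit is a circle, which is a magnetic geodesic.
\end{ex}

\begin{ex}[The bound $|a|<2$]
The maps $F_n=n^{-1}e^{it}(\cos\theta,\sin\theta)$, $t\in\R/2\pi n^2\Z$, have $\alpha=2\,dt$ and area $4\pi^2$. They converge to a point, and all the area is lost in a neck with $(a,b)=(2,0)$.
\end{ex}

\begin{ex}[The bound $\beta<\pi/2$]\label{fill}
In a flat torus $M=\C^2/\Gamma$, take closed geodesics with unit directions $v_n$ and lengths $\ell_n\to\infty$. Let $w_n$ be a unit vector Hermitian orthogonal to $v_n$, and put
\[
F_n=\ell_n^{-1}(t\,v_n+e^{i\theta}w_n),\qquad t\in\R/\ell_n^2\Z .
\]
These are conformal HSL tori with $\alpha=d\theta$ and area $2\pi$. Since $|dF_n|\to0$ uniformly, every limit component is constant, and all the area is lost. If the geodesics equidistribute, the images converge to the whole of $M$.

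We check \eqref{slope} with $\beta=\pi/2$. Under a conformal embedding of a cylinder in the domain, $d(t+i\theta)$ pulls back to $\Phi\,d\zeta$, and $\mathcal W=\frac14\int|\Phi|^2$. Koebe's theorems bound $|\Phi|$ and $|\Phi'/\Phi|$, so \eqref{neckform} holds. If $k\ne0$, then $\int|\Phi|^2\le C$. If $k=0$ and $T$ and $n$ are large, then $\oint\Phi\,d\zeta$ is a primitive lattice vector of bounded length, so it equals $\pm2\pi i$. Then \eqref{neckform} gives $\int|\Phi|^2\le2\pi T+C$.
\end{ex}

\begin{ex}[Spiral points]
Circle invariant HSL surfaces in $\mathbb{CP}^2$ are well known; see for instance \cite{CLU}. We select a degenerating family. In an affine chart with K\"ahler potential $\log(1+|z|^2)$, let
\[
F=z(t)(\cos\theta,\sin\theta),\qquad s=\frac{|z|^2}{1+|z|^2},\qquad \frac{z'}z=\frac{e^{i\chi}}{\sqrt{1-s}} .
\]
Then $F$ is conformal and Lagrangian, with area form $s\,dt\,d\theta$ and $\alpha=d\chi+(2-3s)\,d\arg z$. Fix $0<a<1$. The equation $\alpha=a\,dt$ has the first integral $I=s(\sqrt{1-s}\,\sin\chi-a/2)$, and
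\[
s'^2=4s^2(1-s)-(as+2I)^2 .
\]
For small $I>0$, the functions $s$ and $\chi$ are periodic. As $I\to0$, the period $T(I)$ tends to infinity while $\int_0^{T(I)}s\,dt$ stays bounded. Since $(\arg z)'\ge a/2$, the increment of $\arg z$ over a period tends to infinity, and it is continuous in $I$. So $F$ closes up after one period for a sequence $I_n\to0$.

These tori have bounded area and $\mathcal W=\frac\pi2a^2T(I_n)\to\infty$. As in Example \ref{fill}, they satisfy \eqref{slope} with $\beta=\pi a^2/2$, so Theorem \ref{area} applies. The limit is the sphere with $s=\nu^2/\cosh^2(\nu t)$, $\nu^2=1-a^2/4$. It has two singular points, modelled on $\mathbf C_{1,1,\pm a}$.
\end{ex}

\end{document}
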